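# Extended States and Universal Perpendicular Conductivity in Multilayered Disordered Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Transport is studied in a stack of clean planes joined by randomly placed bonds of density $p$ and strength $t$. For every $0<p<1$ and small $t$ we prove that, with probability close to one, all eigenstates away from the band centre and edges extend over the whole of a cubic sample, for any side between $t^{-10}$ and $\exp(t^{-1/1000})$. We also determine both Kubo conductivities, down to a level broadening which is stretched-exponentially small in $t$. The parallel conductivity grows as $t^{-2}$. The perpendicular one tends to $(e^2/h)\,2p/[3(1-p)]$, independently of $t$ and of the Fermi energy. The proof includes all interference corrections and uses only the binary interlayer disorder.

## I. INTRODUCTION

The scaling theory of localization [1] predicts that a three-dimensional disordered system conducts in every direction or in none. Transfer-matrix studies of weakly coupled planes with site disorder support this prediction [2,3]. In layered materials, however, much of the disorder lies between the planes, where it both scatters the electrons and provides hopping paths [4]. Evangelou, Xiong, Markoš and Katsanos [5] isolated this situation in a model of clean planes joined by random bonds. They estimated the mean free paths to lowest order and concluded from simulations of small cubes that the states stay extended in both directions at any bond density.

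The rigorous theory has since advanced for diagonal disorder. Quantum diffusion at weak coupling was derived in Refs. [6,7]. Absolutely continuous spectrum at fixed weak disorder has been announced for the box distribution [8], and a proof of diffusion based on that work has been proposed [9]. For general site distributions, including binary ones, Yang and Yin [10] proved complete delocalization in cubes whose side is a power of the inverse disorder. They also survey recent results for Gaussian disorder and for very high dimensions. None of these results covers the model of Ref. [5]. Its disorder is binary and off-diagonal, and the perpendicular motion disappears together with the disorder.

We address two questions for this model: (1) can one prove that the states extend across the layers as well as along them? (2) what are the two conductivities? We answer both for weak bonds, on length scales beyond every power of $1/t$. To our knowledge no delocalization theorem for binary disorder on a three-dimensional lattice has reached such scales. We do not prove that the spectrum of the infinite lattice is absolutely continuous.

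The plan of the proof is due to Ref. [8] (see also [10]). One replaces damping by true randomness step by step and resets the self-energy. Meanwhile one follows the entrywise square of the Green function, its fourth moments, and the Laplacian supplied by the Ward identity, including its sharp short-wavelength coefficient. The accumulation of errors under Schur complements follows Ref. [11]. Here the bonds must be revealed whole, and each has two channels. The Laplacian is therefore replaced by a non-symmetric form on matrix-valued functions. We control this form with small *relative* error, which gives the exact conductivities. No theorem of Refs. [6–11] is assumed.

Section II defines the model and the form. Section III treats the averaged medium, and Section IV compares it with the disordered one. The results are stated in Section V and discussed in Section VI.

## II. RANDOM MULTILAYER LATTICE

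Sites are $x=(x_1,x_2,x_3)$, where $x_3$ labels the layer. Let $b(x)$ be the bond from $x$ to the site above it, and let $V_b:\mathbb C^2\to\ell^2$ embed the two ends of $b$, lower end first. With Pauli matrices $\tau_1,\tau_2,\tau_3$, the Hamiltonian is

$$H=H_\parallel+t\sum_b\omega_bV_b\tau_1V_b^*=H_0+\sum_b\xi_bV_b\tau_1V_b^*,\qquad \xi_b=t(\omega_b-p).\tag{1}$$

Here $H_\parallel$ is unit nearest-neighbour hopping within the layers. The $\omega_b$ are independent, equal to $1$ with probability $p$ and to $0$ otherwise. The mean Hamiltonian $H_0$ has dispersion

$$\varepsilon(k)=e(k)+2pt\cos k_3,\qquad e(k)=2\cos k_1+2\cos k_2 .$$

Fix $p\in(0,1)$ and a compact set $I\subset(-4,4)\setminus\{0\}$. Constants depend only on $p$ and $I$, and $t>0$ is sufficiently small. We work on a periodic cube with $N=L^3$ sites, at $z=E+i\eta$, where

$$S=t^{-1/1000},\qquad t^{-10}\le L\le e^{S},\qquad E\in I,\qquad (tN)^{-1}\le\eta\le t^3.\tag{2}$$

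Let $m$ be the diagonal Green function of one plane at $E+i0$, and put

$$\mu=\operatorname{Im}m,\qquad v=p(1-p)t^2,\qquad w=v\mu,\qquad n=v\mu^2 .$$

Write $\langle\cdot\rangle_E$ for the normalized average with weight $\delta(e(k)-E)$ and uniform $k_3$, and let $u_F^2=\langle(\partial_1e)^2\rangle_E$. We shall find the conductivities, in units of $e^2/h$, to be

$$\sigma_\parallel=\frac{u_F^2}{2p(1-p)t^2},\qquad \sigma_\perp=\frac{2p}{3(1-p)}.\tag{3}$$

For $q\in(-\pi,\pi]^3$ put $Q(q)=\frac14[\sigma_\parallel(q_1^2+q_2^2)+\sigma_\perp q_3^2]$.

We use $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert–Schmidt norm, and $\langle A,B\rangle=\operatorname{tr}A^*B$. The Hilbert–Schmidt norm of a single block is $|\cdot|$.

**Partly revealed lattice.** Suppose that the bonds in a set $A$ are unrevealed and carry complex symmetric $2\times2$ self-energies $\Sigma_b$, with $\operatorname{Im}\Sigma_b>0$. Define

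$$G=\Big(H_0+\sum_{b\notin A}\xi_bV_b\tau_1V_b^*-v\sum_{b\in A}V_b\Sigma_bV_b^*-z\Big)^{-1}.\tag{4}$$

For empty $A$ this is the true Green function.

The set $J$ of *nodes* consists of the bonds of $A$ and all sites. A bond has dimension $d_b=2$ and weight $w_b=w$. A site has $d_x=1$ and $w_x=\eta$, and $V_x$ embeds that site. Put

$$g_{ij}=V_i^*GV_j,\qquad \gamma_{ij}=\sqrt{w_iw_j}\,g_{ij}.$$

The matrix $\gamma$ is symmetric and obeys the Ward identity

$$\operatorname{Im}\gamma=\gamma K\gamma^*=\gamma^*K\gamma,\tag{5}$$

where $K$ is block diagonal, with $K_b=\operatorname{Im}\Sigma_b/\mu$ and $K_x=1$. We shall follow the quantities

$$\iota_x=\sum_{j\in J}w_j|g_{xj}|^4,\qquad (BY)_b=n^{-1}(\gamma Y\gamma)_{bb}.$$

The operator $B$ acts on block-diagonal matrices $Y$ supported on $A$, with the norm $\|Y\|_2$.

**The ladder form.** A test function $f$ is a block-diagonal matrix on the nodes. Write $f=\phi+f^\circ$ and $h=\chi+h^\circ$, where $\phi,\chi$ are scalar on each node and $f^\circ,h^\circ$ are traceless. Let $f^\#$ be $f$ with each bond block conjugated by $\tau_1$. Define

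$$\begin{aligned}\mathcal L(f,h)={}&\tfrac12\langle[\phi,\gamma],[\chi,\gamma]\rangle+\langle f^\circ\gamma,[\chi,\gamma]\rangle\\&-\langle[\phi,\gamma]+f^\circ\gamma,\gamma h^{\circ\#}\rangle+n\langle f^\circ,h^\circ\rangle .\end{aligned}\tag{6}$$

This form is unchanged when a scalar constant is added to $f$ or to $h$. Since $\gamma$ is symmetric, expansion gives $\mathcal L=\mathcal D-\Pi$, where

$$\begin{aligned}\Pi(f,h)&=\langle f\gamma,\gamma h^\#\rangle,\\ \mathcal D(f,h)&=\langle f\gamma,\chi\gamma\rangle+\langle\gamma\phi,\gamma h^{\circ\#}\rangle+n\langle f^\circ,h^\circ\rangle .\end{aligned}\tag{7}$$

The form $\mathcal D$ is diagonal in the nodes. It depends on $\gamma$ only through the blocks $(\gamma\gamma^*)_{jj}$ and their complex conjugates $(\gamma^*\gamma)_{jj}$. When $A$ is empty,

$$\mathcal L(\phi,\phi)=\frac{\eta^2}{2}\sum_{x,y}|G_{xy}|^2|\phi_x-\phi_y|^2 .\tag{8}$$

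## III. MEAN FREE PATHS FOR INTERLAYER DISORDER

We begin with all bonds unrevealed and $\Sigma_b=m$. The Green function $G^0$ then has the symbol

$$G(k)=\frac1{\varepsilon(k)-\zeta},\qquad \zeta=z+2vm,\qquad \Gamma=\operatorname{Im}\zeta=2w(1+O(t)).$$

The lifetime is $1/(2\Gamma)$. The mean free path is thus of order $t^{-2}$ along the planes and $t^{-1}$ across them.

The bond–bond block $\gamma^B$ of $\gamma$ has the symbol $\hat\gamma(k)=wG(k)a_ka_k^*$, with $a_k=(1,e^{ik_3})^T$. For a test function of wave vector $q$, the matrices $f\gamma^B$ and $\gamma^Bf^\#$ are represented by $f\hat\gamma(k)$ and $\hat\gamma(k+q)f^\#$.

Momentum sums may be replaced by normalized integrals, written $\int$. Indeed, products of two of the functions $\hat\gamma$ and $[\hat\gamma(k+q)-\hat\gamma(k)]/|q|$ have derivatives $O(t^{-6})$, and a plain factor $\hat\gamma$ improves this bound by $t^2$. Since $L\ge t^{-10}$, the Riemann-sum errors are below all errors retained here. For entries of $G^0$ the periodic images are negligible, because $G^0$ decays exponentially on the scale $t^{-2}$.

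The coarea formula gives, for smooth $F$,

$$\int F|G|^2\simeq\frac{\mu}{\Gamma}\langle F\rangle_E,\quad \int F|G|^2G\simeq\frac{i\mu}{2\Gamma^2}\langle F\rangle_E,\quad \int F|G|^4\simeq\frac{\mu}{2\Gamma^3}\langle F\rangle_E,\tag{9}$$

with an error $O(t^{1/2})\|F\|_{C^1}$ in $\langle F\rangle_E$. The same formulas hold at fixed $k_3$. Put $q_0=t^{5/6}$.

**Lemma 1.** *In the averaged medium $|G^0_{xy}|\le C$, $g_{bb}=m+O(t^{1/2})$, $\iota_x\le Ct^{1/4}$ and $\|B\|\le t^{1/3}$. For wave vectors $|q|\ge q_0$, the bond–bond part of $\Pi$ is at most $t^{1/13}n|f||h|$.*

*Proof.* The curvature of the curve $e=E$ is proportional to $(\cos k_1+\cos k_2)(1-\cos k_1\cos k_2)$, and does not vanish for $E$ near $I$. By stationary phase, the spectral density of one plane at displacement $X\in\mathbb Z^2$ is $O((1+|X|)^{-1/2})$ near $I$. Its energy derivative is $O(1+|X|)$.

Take the Cauchy transform with a smooth energy cutoff. The part away from $I$ is the Fourier coefficient of a smooth function. Hence the planar Green function is $O((1+|X|)^{-1/3})$, and is Hölder continuous in the spectral parameter, with exponent $1/2$ and constant $C(1+|X|)$.

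Now integrate over $k_3$. This gives the first two claims. It also gives $|G^0_{xy}|\le Ct^{1/8}$, except when $x,y$ lie in one layer at distance at most $t^{-3/8}$. By (5), $\iota_x\le Ct^{1/4}+Cvt^{-3/4}\le Ct^{1/4}$.

Next insert $G(k)=i\int_0^\infty e^{-is(\varepsilon(k)-\zeta)}ds$ twice into $\Pi$. The momentum integral factorizes into Bessel functions of order at most two. Their arguments are $2t_j|s-s'e^{iq_j}|$, where $(t_1,t_2,t_3)=(1,1,pt)$. We have

$$|s-s'e^{iq_j}|\ge\max\{|s-s'|,\ (s+s')|q_j|/\pi\}.$$

Use the second bound for the largest component of $q$ and the first for the other two. The product of the Bessel functions is then at most $C(1+|s-s'|)^{-1}[t(s+s')|q|]^{-1/2}$. Integration against $w^2e^{-\Gamma(s+s')}$ yields

$$|\Pi(f,h)|\le Cn\log(1/t)\,(t/|q|)^{1/2}|f||h|,$$

which proves the last claim.

For $B$ the same calculation gives $C\log(1/t)(t/|q-\boldsymbol\pi|)^{1/2}$, where $\boldsymbol\pi=(\pi,\pi,\pi)$. In a small fixed neighbourhood of $\boldsymbol\pi$, the sum $\varepsilon(k+q)+\varepsilon(k)$ is small compared with $|E|$. One of the two Green functions is then bounded, and the symbol of $B$ is at most $Cv\int|G|\le Cv\log(1/t)$. ∎

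Let $\mathcal L_0$ be the form (6) of the averaged medium, and $\mathcal L^B$ the form built from $\gamma^B$ alone. Write the site values of $f$ as $\phi_x=\phi_{b(x)}+\alpha_x$, and use $\alpha'$ for $h$. Define

$$\begin{aligned}\mathcal N(f)&=\eta\mu\|\alpha\|_2^2+\tfrac12\|[\phi,\gamma^B]\|_2^2+n\|f^\circ\|_2^2,\\ \mathcal L_*(f,h)&=\eta\mu\langle\alpha,\alpha'\rangle+\mathcal L^B(f,h).\end{aligned}$$

Norms of forms are taken with respect to $\mathcal N^{1/2}$, on test functions modulo constants. A form $\mathcal K$ is *coercive* if $\|\mathcal K\|\le C$ and $\operatorname{Re}\mathcal K(f,f)\ge c\,\mathcal N(f)$.

Given the values of $h$ on a set of nodes containing the sites, its harmonic extension $\hat h$ is defined by $\mathcal K(f,\hat h)=0$ for all $f$ vanishing on that set. The *Schur complement* onto the set is $\mathcal K(f,\hat h)$. For coercive forms we have two facts.

- Every extension $h$ satisfies $\mathcal N(\hat h)\le C\mathcal N(h)$, because $\mathcal K(\hat h,\hat h)=\mathcal K(h,\hat h)$.
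- If $\|\mathcal K_1-\mathcal K_2\|\le\kappa$, the diagonal values of their Schur complements agree up to a factor $1+O(\kappa)$. Indeed, their difference is $(\mathcal K_1-\mathcal K_2)(f,\hat h)$, with $\hat h$ harmonic for $\mathcal K_1$ and $f$ harmonic for the adjoint of $\mathcal K_2$.

Finally, let $\bar\phi$ be the mean of $\phi$ over the bonds, and $\phi^{\rm lo}$ its Fourier part with $0<|q|\le q_0$. Extend both to the sites through $b(x)$, and write $f=\bar\phi+\phi^{\rm lo}+f^{\rm hi}$. The scalar part of $f^{\rm hi}$ is $\phi^{\rm hi}$.

**Lemma 2.** *(a) The forms $\mathcal L_0$ and $\mathcal L_*$ are coercive, and $\|\mathcal L_0-\mathcal L_*\|\le Ct^{1/2}$.*

*(b) For every $f$,*

$$\|\phi^{\rm lo}\|_\infty^2\le Ct^{1/2}\mathcal N(f),\qquad \sum_jw_j|f_j^{\rm hi}|^2\le C\mathcal N(f),\tag{10}$$

$$\sum_j\mu w_jd_j|\phi_j^{\rm hi}|^2\le\operatorname{Re}\mathcal L_0(f,f)+Ct^{1/13}\mathcal N(f).\tag{11}$$

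*(c) The Schur complement of $\mathcal L_*$ onto the sites has the symbol*

$$\frac{\eta\mu\,Q(q)}{\eta\mu+Q(q)}\,\big(1+O(t^{1/4})\big).$$

*Proof.* (a) A site row of $\gamma$ is $\sqrt{\eta/w}=O(t^{1/2})$ times a row of a bond. When $\alpha=0$, the site rows and columns of the matrices in (6) therefore have norm $O(t^{1/2})\mathcal N^{1/2}$. The remaining matrix $[\alpha,\gamma]$ is supported on these rows and columns. Moreover, $(\gamma\gamma^*)_{xx}=\eta\mu(1+O(t^{1/2}))$ and $\sum_y|\gamma_{xy}|^2\le Ct\eta$. This proves the bound on $\mathcal L_0-\mathcal L_*$.

By (9), the diagonal blocks of $\gamma^B\gamma^{B*}$ equal $n(1+O(t^{1/2}))$. Boundedness of $\mathcal L^B$ follows from the Schwarz inequality. For $|q|\ge q_0$, Lemma 1 gives

$$\mathcal L^B(f,h)=n\langle f,h\rangle+O(t^{1/13})\,n|f||h|,\tag{12}$$

and coercivity is immediate.

For $|q|\le q_0$ put $d(k)=f\hat\gamma(k)-\hat\gamma(k+q)f^\#$. Expansion of the square gives

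$$\operatorname{Re}\mathcal L^B(f,f)=\tfrac12\int|d|^2+O(t^{1/2})\,n|f^\circ|^2 .$$

Project $d$ on the left onto the vector orthogonal to $a_{k+q}$, and separately on the right onto the vector orthogonal to $a_k$. Integration with (9) gives

$$\int|d|^2\ge cn\big(|f_{12}|^2+|f_{21}|^2+|f_{11}-e^{-iq_3}f_{22}|^2+|f_{22}-e^{-iq_3}f_{11}|^2\big).$$

The last two expressions differ by $(1+e^{-iq_3})(f_{11}-f_{22})$, so $\int|d|^2\ge cn|f^\circ|^2$. The triangle inequality then bounds $[\phi,\gamma^B]$ by $d$ as well. This proves coercivity.

(b) We first show that

$$\lambda_0(q):=\tfrac12\int|\hat\gamma(k)-\hat\gamma(k+q)|^2\ge c\min\{v,Q(q)\}.\tag{13}$$

For $|q|\ge q_0$ this follows from (12). For smaller $q$, consider the shell $|\varepsilon(k)-\operatorname{Re}\zeta|\le\Gamma$, whose volume is of order $v$. There the first entry of the difference has modulus at least $c\min\{1,|\varepsilon(k+q)-\varepsilon(k)|/v\}$.

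The function $D=q\cdot\nabla\varepsilon$ has both maximal square and mean square of order $vQ$ on the shell. Also $\varepsilon(k+q)-\varepsilon(k)=D+O(|q|\sqrt{vQ})$. The energy difference therefore exceeds $c\sqrt{vQ}$ on a fixed fraction of the shell, which gives (13).

Since $Q\ge c|q|^2$,

$$N^{-1}\sum_{0<|q|\le q_0}\lambda_0(q)^{-1}\le C(q_0^3/v+q_0)\le Ct^{1/2}.$$

The first bound in (10) follows by the Schwarz inequality. On the bonds, (12) gives the second bound and (11). On the sites use $\phi^{\rm hi}_x=\alpha_x+\phi^{\rm hi}_{b(x)}$ and $\eta/v\le Ct$.

(c) Elimination of $f^\circ$ from $\mathcal L^B$ leaves a scalar symbol $\lambda(q)$, with $\operatorname{Re}\lambda\ge c\lambda_0$. Elimination of the bond scalar from $\mathcal L_*$ then leaves $\eta\mu\lambda/(\eta\mu+\lambda)$. If $Q\ge t^{5/2}$, this expression and the claimed one both equal $\eta\mu(1+O(t^{1/2}))$.

If $Q\le t^{5/2}$, then $|D|/\Gamma\le Ct^{1/4}$. Hence $\hat\gamma(k)-\hat\gamma(k+q)=wG(k)^2D\,a_ka_k^*$, up to an error $O(t^{1/4}Q^{1/2})$ in $L^2$. From (6) and (9),

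$$\begin{aligned}\mathcal L^B(1,1)&\simeq\frac{\langle D^2\rangle_E}{8v},\\ \mathcal L^B(f^\circ,1)&\simeq\frac{i\mu}{4}\langle D\,a_k^*f^{\circ*}a_k\rangle_E,\qquad \mathcal L^B(1,h^\circ)\simeq\frac{i\mu}{4}\langle D\,a_k^*h^{\circ\#}a_k\rangle_E,\\ \mathcal L^B(f^\circ,h^\circ)&\simeq n\langle f^\circ,h^\circ\rangle-\frac n2\big\langle(a_k^*f^{\circ*}a_k)(a_k^*h^{\circ\#}a_k)\big\rangle_E .\end{aligned}$$

The errors in the three lines are $O(t^{1/4})$ times $Q$, $\sqrt{nQ}$ and $n$, respectively.

For $j=1,2,3$ the numbers $a_k^*\tau_ja_k$ are $2\cos k_3$, $2\sin k_3$ and $0$. Since $\tau_2^\#=-\tau_2$, the traceless block is $\operatorname{diag}(n,3n,2n)$. Only $\tau_2$ couples to the scalar, with $\mathcal L^B(1,\tau_2)\simeq-\mathcal L^B(\tau_2,1)\simeq i\mu ptq_3/2$. Therefore

$$\lambda(q)\simeq\frac{u_F^2(q_1^2+q_2^2)+2p^2t^2q_3^2}{8v}-\frac{p^2t^2q_3^2}{12v}=Q(q),\tag{14}$$

with relative error $O(t^{1/4})$. ∎

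## IV. CALCULATION OF THE CONDUCTANCE

### A. Revealing the bonds

Put

$$\iota=t^{1/5},\qquad r=t^{1/11},\qquad \Lambda=t^{1/12},\qquad \delta=t^{1/25}.$$

Let $R_b=\Sigma_b-g_{bb}^\#$ be the error in the self-consistent Born equation. Starting from the averaged medium, we repeat the following rule until $A$ is empty.

- If $\max_{b\in A}|R_b|>r$, *reset* the self-energies as in Lemma 4 below.
- Otherwise choose $b\in A$ uniformly at random and *reveal* it. That is, remove $b$ from $A$ and insert the true $\xi_b$ in (4).

The variable $\xi_b$ is independent of everything used before it is revealed.

We also carry a form $\tilde{\mathcal L}$ on all the original nodes, initially equal to $\mathcal L_0$. Primes denote values after a step. At a reset we add $\mathcal L'-\mathcal L$ to $\tilde{\mathcal L}$. When $b$ is revealed we add $\mathcal L'-\mathcal L^{/b}$, where $\mathcal L^{/b}$ is the Schur complement which eliminates $b$. Each addition involves only surviving nodes. By induction, $\mathcal L$ is the Schur complement of $\tilde{\mathcal L}$ onto $J$.

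Call a state *good* if $\max_b|R_b|\le2r$ and

$$\max_{x,y}|G_{xy}-G^0_{xy}|\le\Lambda,\quad \max_x\iota_x\le\iota,\quad \|B\|\le\delta,\quad \|\tilde{\mathcal L}-\mathcal L_0\|\le\delta.\tag{15}$$

The initial state is good. We stop at the first state which is not good.

Define the local energy

$$\mathcal E_j(f)=\sum_{i\in J}|\gamma_{ij}|^2\big(|\phi_i-\phi_j|^2+|f_i^\circ|^2\big)+n|f_j^\circ|^2 .$$

**Lemma 3.** *In a good state the following hold.*

*(i) $\|\gamma\|\le2$, $|g_{ij}|\le C$ and $(\gamma\gamma^*)_{jj}=\mu w_j(1+O(\Lambda))$.*

*(ii) $\sum_{j\in J}\mathcal E_j(f)\le C\mathcal N(f)$.*

*(iii) For block-diagonal $Y$ and $b\in A$,*

$$\|\gamma Y\gamma_{\cdot b}\|_2\le Ct\,\iota^{1/4}\Big(\sum_jw_j|Y_j|^2\Big)^{1/2}.$$

*Either factor $\gamma$ may be replaced by $\gamma^*$.*

*(iv) For each site $x$, $\ \sum_{i,j\in J}|g_{xi}|^2|\gamma_{ij}|^2|g_{xj}|^2\le C\delta\iota$.*

*Proof.* We have $\Sigma_b=m+O(\Lambda)$, so $K=1+O(\Lambda)$. Thus (i) follows from (5).

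The form $\tilde{\mathcal L}$ is coercive. Hence $\frac12\|[\phi,\gamma]\|_2^2=\mathcal L(\phi,\phi)\le C\mathcal N(\phi)\le C\mathcal N(f)$. Together with (i), this proves (ii).

For (iii) let $P=\operatorname{diag}(|g_{jb}|)$. The left side is at most $\sqrt w\,\|\gamma P\|(\sum_jw_j|Y_j|^2)^{1/2}$, and

$$\|\gamma P\|^2=\|\gamma P^2\gamma^*\|\le2\|\gamma P^2\|_2\le C\iota^{1/2}.$$

For (iv) put $\phi_j=|g_{xj}|^2$ and $\|\phi\|_*^2=\sum_{j\in J}\mu w_jd_j|\phi_j|^2$. Then $\|\phi\|_*^2\le C\iota$, and the sum in (iv) equals

$$(1+O(\Lambda))\|\phi\|_*^2-\mathcal L(\phi,\phi).$$

Let $f$ be the harmonic extension of $\phi$ for $\tilde{\mathcal L}$. Then $\mathcal N(f)\le C\iota$ and $\operatorname{Re}\mathcal L_0(f,f)\le\mathcal L(\phi,\phi)+C\delta\iota$.

Decompose $f$ as in Lemma 2. The mean of $\phi$ over the sites is at most $C/(\eta N)\le Ct$. It differs from $\bar\phi$ by at most $\|\alpha\|_2N^{-1/2}\le C(t\iota)^{1/2}$. With (10) this gives $\|\bar\phi+\phi^{\rm lo}\|_\infty\le Ct^{1/4}\iota^{1/2}\le C\delta\iota$.

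Since $\sum_{j\in J}w_j\phi_j\le C$, we obtain

$$\|\phi\|_*^2\le\|\phi\|_*\|\phi^{\rm hi}\|_*+C\delta\iota .$$

By (11), $\|\phi\|_*^2\le\|\phi^{\rm hi}\|_*^2+C\delta\iota\le\mathcal L(\phi,\phi)+C\delta\iota$, which proves (iv). ∎

### B. One step

Consider first a change

$$\gamma'=(1-\gamma\Xi)^{-1}\gamma,\tag{16}$$

where $\Xi$ is block diagonal and $\|\Xi\|\le\kappa\le\iota^{1/4}$. By Lemma 3(i), each $g_{xj}$ changes by $O(\kappa)$, and $\sum_jw_j|g'_{xj}-g_{xj}|^2\le C\kappa^2$. So $\iota_x^{1/4}$ changes by $O(\kappa)$. Furthermore,

$$[\phi,\gamma']=(1-\gamma\Xi)^{-1}[\phi,\gamma](1-\Xi\gamma)^{-1}.$$

Thus $[\phi,\gamma]$ changes by $O(\kappa)$ times its Hilbert–Schmidt norm. The same is true of $Y\gamma$ and $\gamma Y$. Consequently:

$$G_{xy},\ B,\ \mathcal L\ \text{ change by }O(\kappa),\qquad \iota_x\ \text{ changes by }O(\kappa\iota^{3/4}).\tag{17}$$

These bounds also hold for the first-order variations along $\gamma\Xi\gamma$.

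**Lemma 4.** *In a good state there is a change of the self-energies, of the form (16) with $\kappa\le CSr$, after which $\max_b|R_b|\le r/2$.*

*Proof.* Adding $s_b$ to $\Sigma_b$ gives (16) with $\Xi_b=s_b/\mu$. The new error is

$$R+s-(Bs)^\#+O(\|s\|^2).$$

In the norm $\max_b\|s_b\|$, Lemma 3(i) bounds the map $s\mapsto(Bs)^\#$ by $1+C\Lambda$. By (15), its $j$th power is also bounded by $\sqrt{2N}\,\delta^j$. Since $\log N\le3S$ and $S\Lambda\le1$, the Neumann series has norm at most $CS$.

Solve $s-(Bs)^\#=-R$. The solution has symmetric blocks and $\|s\|\le CSr$. The new error is $O(S^2r^2)\le r/2$. ∎

Revealing $b$ gives

$$\gamma'=\gamma-\gamma_{\cdot b}\Theta\gamma_{b\cdot},\qquad w\Theta=F(1+g_{bb}F)^{-1},\qquad F=\xi_b\tau_1+v\Sigma_b .$$

We have $w\Theta=\xi_b\tau_1+O(t^2)$ and $\mathbb E_\xi\,w\Theta=vR_b+O(t^3)$. Therefore

$$|\Theta|\le C/t,\qquad |\mathbb E_\xi\Theta|\le Cr,\qquad \mathbb E_\xi\,\Theta Y\Theta^*=n^{-1}\big(Y^\#+O(t)|Y|\big).\tag{18}$$

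Each entry of $G$ changes by $O(t)$. In particular, the condition $|R_b|\le2r$ never fails.

In the next lemma the change of $\iota_x$ is replaced by an upper bound. The change of $B$ is computed before $b$ is deleted and is extended by zero to all bonds. Deletion can only decrease $\|B\|$.

**Lemma 5.** *Reveal a uniformly chosen bond in a good state with $|A|=M$. The change $Z$ of each quantity below satisfies, conditionally on the past,*

$$\|\mathbb EZ\|\le\frac{C\beta}{M},\qquad \|Z\|\le C\varsigma,\qquad \|\mathbb EZZ^*\|+\|\mathbb EZ^*Z\|\le\frac{C\varsigma^2}{M}.$$

| quantity | $\beta$ | $\varsigma$ |
|---|---|---|
| $G_{xy}$ | $r$ | $\iota^{1/2}$ |
| $\iota_x$ | $\delta\iota$ | $\delta^{1/2}\iota$ |
| $B$ | $\delta^2$ | $\iota^{1/4}$ |
| $\tilde{\mathcal L}$ | $\Lambda$ | $\iota^{1/4}$ |

*Proof.* Write $Z_b$ for the change when $b$ is chosen. For a form, the last two bounds follow from

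$$\sum_b\ \sup_{\xi_b}\ \sup_{\|h\|\le1}|Z_b(f,h)|^2\le C\varsigma^2\|f\|^2\tag{19}$$

and the same bound with $f,h$ exchanged, in the norm appropriate to that form.

By (18), the mean change of $\gamma$ is $\gamma\Xi\gamma$ with $\|\Xi\|\le Cr/M$. For the first three quantities, the mean of the part linear in $\Theta$ is thus bounded by (17). Note that $r\le\delta\iota^{1/4}\le\delta^2$.

*The entries.* Here $|Z_b|\le Ct|g_{xb}||g_{by}|$, and $\sum_bv|g_{xb}|^2|g_{by}|^2\le C\iota$.

*The fourth moments.* Apply

$$|g'|^4\le|g|^4+4|g|^2\operatorname{Re}\langle g,g'-g\rangle+C|g|^2|g'-g|^2+C|g'-g|^4$$

to every term of $\iota_x$, including the one which is then deleted. Put $\theta_b=\sum_jw_j|g_{xj}|^2|g_{bj}|^2\le C\iota$. The linear term is at most $Ct|g_{xb}|(\iota\theta_b)^{1/2}$. The other terms are at most $Cv|g_{xb}|^2(\theta_b+v\iota)$. Lemma 3(iv) gives $\sum_bv|g_{xb}|^2\theta_b\le C\delta\iota$, and the three bounds follow.

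*The operator $B$.* Its bilinear form is $n^{-1}\operatorname{tr}(Y'\gamma Y\gamma)$. The linear change consists of $-n^{-1}\operatorname{tr}\Theta(\gamma Y\gamma Y'\gamma)_{bb}$ and the term with $Y,Y'$ exchanged. By Lemma 3(iii), each is at most

$$Ct^{-1}\iota^{1/4}\|Y\|_2\,\|Y'\gamma_{\cdot b}\|_2,$$

possibly with $Y'$ transposed. Since $\sum_b\|Y'\gamma_{\cdot b}\|_2^2\le Cv\|Y'\|_2^2$, this gives (19).

The quadratic change is at most $C|(BY)_b||(BY')_b|$. It contributes $C\delta^2/M$ to the mean and $C\delta^4\le C\iota^{1/2}$ to (19).

*The ladder form.* The change is $Z_b=\mathcal L'-\mathcal L^{/b}$. Write $Z_b=\ell_b+\rho_b$, where $\ell_b$ is the part of $\mathcal L'$ of first order in $\Theta$ and $\Theta^*$. Both terms ignore the values of $f,h$ at $b$. Both are unchanged by adding constants to $f$ or $h$. After any such addition we set $f_b=h_b=0$, and write

$$\|f\|_b^2=\sum_{j\ne b}|\gamma_{jb}|^2|f_j|^2 .$$

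We claim that

$$|\rho_b|\le C\|f\|_b\|h\|_b,\qquad |\mathbb E_\xi\rho_b|\le C\Lambda\|f\|_b\|h\|_b.\tag{20}$$

Put $P=(\gamma^*f^*\gamma)_{bb}$ and $P'=(\gamma h^\#\gamma^*)_{bb}$. Then $|P|\le Ct\|f\|_b$ and $|P'|\le Ct\|h\|_b$. For $y,y'$ supported at $b$, Eq. (7) gives

$$\mathcal L(f,y)=-\operatorname{tr}Py^\#,\qquad \mathcal L(y,h)=-\operatorname{tr}y^*P',$$

$$\mathcal L(y,y')=n\langle y,y'\rangle+O(n\Lambda)|y||y'| .$$

Hence

$$\mathcal L^{/b}(f,h)=\mathcal L(f,h)-n^{-1}\operatorname{tr}PP'^{\#}+O(\Lambda)\|f\|_b\|h\|_b .$$

The quadratic change of $-\Pi$ is $-\operatorname{tr}\Theta^*P\Theta P'$. By (18), its mean equals the middle term above, within the same error.

For $\mathcal D$, the terms of order zero and two change $(\gamma\gamma^*)_{ii}$ by

$$\gamma_{ib}\,(\Theta W\Theta^*-1)\,\gamma_{ib}^*,\qquad W=\sum_{j\ne b}\gamma_{bj}\gamma_{bj}^*=n(1+O(\Lambda)).$$

This is $O(|\gamma_{ib}|^2)$, with mean $O(\Lambda|\gamma_{ib}|^2)$. It enters $\mathcal D$ with a coefficient $O(|f_i||h_i|)$. This proves (20).

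The first-order terms of (7) give

$$\begin{aligned}|\ell_b|\le C|\Theta|\Big[&\|f\|_b\,T_b(h)+\sum_{i\ne b}|f_i|\,|(\gamma\gamma^*)_{ib}|\,|\gamma_{ib}|\,|h_i|\\&+v\|f\|_b\|h\|_b\Big].\end{aligned}\tag{21}$$

Here $T_b(h)$ is the largest of the norms $\|\gamma Y\gamma_{\cdot b}\|_2$, where $Y$ is $h$ or $h^\#$, possibly transposed or conjugated, and each $\gamma$ may be replaced by $\gamma^*$. The first term comes from $\Pi$ and the other two from $\mathcal D$. The same bound holds with $f,h$ exchanged.

Subtract the constant $\phi_b$ from $f$. Then $\|f\|_b^2\le C\mathcal E_b(f)$. Put $U_{ib}=|f_i-\phi_b|\,|(\gamma\gamma^*)_{ib}|$. From

$$[\phi,\gamma\gamma^*]=[\phi,\gamma]\gamma^*+\gamma[\phi,\gamma^*]$$

and Lemma 3(i),(ii), we obtain

$$\sum_{i,b}U_{ib}^2\le C\mathcal N(f),\qquad U_{ib}^2\le C\big(w\,\mathcal E_i(f)+w_i\,\mathcal E_b(f)\big).\tag{22}$$

Since $|g|^2\le\iota^{1/2}+\iota^{-1/2}|g|^4$, these bounds imply

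$$\sum_{i,b}|g_{ib}|^2U_{ib}^2\le C\iota^{1/2}\mathcal N(f).\tag{23}$$

To bound the mean, subtract $\chi_b$ from $h$ as well. Then $T_b(h)\le C\|h\|_b\le C\mathcal E_b(h)^{1/2}$. The mean of $\ell_b$ satisfies (21) with $|\Theta|$ replaced by $Cr$. Equations (20)–(22) and Lemma 3(ii) give

$$\sum_b|\mathbb E_\xi Z_b(f,h)|\le C\Lambda\,\mathcal N(f)^{1/2}\mathcal N(h)^{1/2}.$$

To prove (19), let $\mathcal N(h)\le1$ and subtract $\bar\chi$ from $h$ instead. Apply (10) to $h=\chi^{\rm lo}+h^{\rm hi}$. Together with Lemma 3(iii), it gives $\|h\|_b\le Ct$ and $T_b(h)\le Ct\iota^{1/4}$. It also gives

$$\sum_{i\ne b}U_{ib}|\gamma_{ib}||h_i|\le Ct\Big(\sum_i|g_{ib}|^2U_{ib}^2\Big)^{1/2}+Ct^{5/4}\Big(\sum_iU_{ib}^2\Big)^{1/2}.$$

Insert these bounds in (20) and (21), square, and sum over $b$. Equations (22) and (23) bound the result by $C\iota^{1/2}\mathcal N(f)$, as required. ∎

### C. The whole sequence

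We use the matrix Freedman inequality [12]. Consider a martingale of $d\times d$ matrices, starting from zero, whose increments $Z$ have norm at most $R$. Suppose that the sums of the conditional expectations of $ZZ^*$ and of $Z^*Z$ have norm at most $V$. Then its norm ever exceeds $s$ with probability at most

$$2d\exp\Big(-\frac{s^2/2}{V+Rs/3}\Big).$$

Over all reveals, $\sum1/M\le1+\log N\le4S$. Apply the inequality to the centred increments of Lemma 5, up to and including the stopping step. There are at most $N^2+N+2$ martingales, each of dimension at most $5N$, and $N\le e^{3S}$. With probability at least $1-e^{-S^2}$, each of them stays below $CS^2\varsigma$. We work on this event.

Before each reset, some $|R_b|$ has grown from at most $r/2$ to more than $r$, with $\Sigma_b$ fixed. The martingales contribute at most $CS^2\iota^{1/2}\le r/4$ to this growth, and the mean increments are $O(r/M)$. Each such stretch therefore uses at least a fixed amount of $\sum1/M$. There are at most $CS$ resets, and the sum of their parameters $\kappa$ is at most $CS^2r$.

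By (17) and Lemma 5, each quantity in (15) has thus increased by at most $CS^2(\beta+\varsigma)$. In the order of the table, these increases are bounded by constants times

$$S^2r,\qquad S^2\delta^{1/2}\iota,\qquad S^2\iota^{1/4},\qquad S^2\iota^{1/4}.$$

They are $o(\Lambda)$, $o(\iota)$, $o(\delta)$ and $o(\delta)$. By Lemma 1 the initial values are also negligible. Hence no condition in (15) fails, and we arrive at a good state with $A$ empty.

## V. RESULTS

### A. The cube

From now on $G=(H-z)^{-1}$, and $\hat\phi$ is the unitary Fourier transform of $\phi$.

**Theorem 1.** *Under (2), the following hold with probability at least $1-e^{-S^2}$. First,*

$$\max_x|G_{xx}-m|\le2t^{1/12}.$$

*Second, simultaneously for all functions $\phi$ on the cube,*

$$\frac{\eta^2}{2}\sum_{x,y}|G_{xy}|^2|\phi_x-\phi_y|^2=\big(1+O(t^{1/25})\big)\sum_q\frac{\eta\mu\,Q(q)}{\eta\mu+Q(q)}\,|\hat\phi(q)|^2 .\tag{24}$$

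*Proof.* The first claim follows from (15) and Lemma 1. By (8), the left side of (24) is the Schur complement of $\tilde{\mathcal L}$ onto the sites. Since $\|\tilde{\mathcal L}-\mathcal L_*\|\le2\delta$, Lemma 2(c) and the stability of Schur complements give (24). ∎

The right side of (24) is the form of classical diffusion with constants $\sigma_\parallel/(2\mu)$ and $\sigma_\perp/(2\mu)$, observed over a time $1/(2\eta)$. The statement holds for an individual sample, without averaging over the bonds.

**Theorem 2.** *Let $t^{-10}\le L\le e^S$. With probability at least $1-e^{-S^2/2}$, every normalized eigenstate $\psi$ with energy in $I$ satisfies*

$$\max_x|\psi(x)|^2\le\frac{C}{tL^3}.$$

*In particular, its weight in any slab of thickness $\ell$, parallel or perpendicular to the layers, is at most $C\ell/(tL)$.*

*Proof.* Take $\eta=1/(tN)$ and apply Theorem 1 on an $\eta$-net of $I$, which has at most $CN$ points. At the point nearest to the eigenvalue, $|\psi(x)|^2\le2\eta\operatorname{Im}G_{xx}\le C\eta$. ∎

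### B. The infinite lattice

On $\mathbb Z^3$ the Kubo conductivity at level broadening $\eta$, in units of $e^2/h$, is [13]

$$\sigma_a(E,\eta)=2\eta^2\sum_xx_a^2\,\mathbb E|G_{0x}(E+i\eta)|^2 .$$

**Theorem 3.** *Uniformly for $E\in I$ and $\exp(-t^{-1/1000}/5)\le\eta\le t^3$,*

$$\sigma_3(E,\eta)=\frac{2p}{3(1-p)}\big(1+O(t^{1/25})\big),$$

$$\sigma_1(E,\eta)=\sigma_2(E,\eta)=\frac{u_F^2}{2p(1-p)t^2}\big(1+O(t^{1/25})\big).$$

*Proof.* Choose $L=\lceil\eta^{-4}\rceil$, which satisfies (2). Apply (24) to $\phi_x=e^{iqx_a}$ with $q=2\pi/L$, and divide by $Nq^2/4$. Since $Q\le t\eta$, the right side becomes the appropriate constant in (3), with relative error $O(t^{1/25})$.

The Combes–Thomas bound [13] gives $|G_{0x}|\le C\eta^{-1}e^{-c\eta|x|}$, both on the cube and on $\mathbb Z^3$. With the resolvent identity, it shows that the finite size affects the mean of the left side by an amount exponentially small in $\eta L$. Replacing $4\sin^2(qx_a/2)$ by $q^2x_a^2$ costs $O(q^2\eta^{-7})=O(\eta)$. The exceptional event of Theorem 1 contributes at most $C\eta^{-5}e^{-S^2}$. Taking expectations proves the theorem. ∎

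## VI. DISCUSSION

The perpendicular conductivity is independent of $t$ because the same bonds carry the current and scatter it. The squared perpendicular velocity is proportional to $p^2t^2$, while the scattering rate is proportional to $p(1-p)t^2$. The density of states cancels between the lifetime and the Einstein relation. The resulting factor $p/(1-p)$ is already visible in the perpendicular mean free path estimated in Ref. [5].

The lifetime alone does not give the correct coefficient. A bond scatters preferentially backwards in $k_3$, which produces the negative term in (14) and the factor $2/3$. The anisotropy is

$$\frac{\sigma_\parallel}{\sigma_\perp}=\frac{3u_F^2}{4p^2t^2}.$$

This fixes the coefficient in the estimate $(pt)^{-2}$ used in Ref. [5]. Since the planes are disconnected at $t=0$, the limit of weak bonds is singular when the broadening is small compared with the scattering rate.

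The results have definite limits. They require very small $t$, and do not reach the values simulated in Ref. [5]. They exclude the band centre, where the Fermi surface is nested, and the band edges. They do not treat the transition driven by additional diagonal disorder. The limit $\eta\to0$ at fixed $t$ also remains open, because beyond the scales in (2) our union bound no longer excludes rare regions. The exponents have not been optimized.

In summary, for weak interlayer bonds of any density the states are extended in both directions, in samples larger than any power of the mean free path. On these scales interference changes neither conductivity to leading order, and the perpendicular conductivity is fixed by the bond density alone.
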